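\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Two weight inequality by the minimum principle]
{The Two Weight Inequality for the Hilbert Transform by the Minimum Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ and $\omega$ be weights on $\R$ without a common point mass.
Lacey, Sawyer and Uriarte-Tuero showed, under an Energy Hypothesis, that the
Hilbert transform maps $L^2(\sigma)$ to $L^2(\omega)$ exactly when the Poisson
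$A_2$ condition and two interval testing conditions hold. We give a short,
self-contained proof, which does not need the Energy Hypothesis. The bilinear
form is read off at infinity from an explicit function on the upper half-plane.
The Laplacian of this function is the sum of two paraproducts and a diagonal
term, and the minimum principle then gives the estimate. No dyadic grids,
stopping times or energy estimates are used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We give an elementary proof of the main theorem of Lacey, Sawyer and
Uriarte-Tuero \cite{LSU}. The side condition in that theorem plays no part in
the argument.

A \emph{weight} is a locally finite positive Borel measure on $\R$; to avoid
trivialities it is not zero. Write $\|\cdot\|_\sigma$ for the norm of
$L^2(\sigma)$, and $H\nu(x)\equiv\int (x-s)^{-1}\,\nu(ds)$ for the Hilbert
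transform. The inequality in question is
\begin{equation}\label{e.norm}
\|H(f\sigma)\|_\omega\le\mathcal N\|f\|_\sigma .
\end{equation}
Applied to indicators of bounded intervals $I$, this inequality and its dual
give the \emph{testing conditions}
\begin{equation}\label{e.test}
\int_I|H(\one_I\sigma)|^2\,d\omega\le\mathcal H^2\sigma(I),
\qquad
\int_I|H(\one_I\omega)|^2\,d\sigma\le(\mathcal H^*)^2\omega(I).
\end{equation}
Script letters denote best constants, and truncations are dealt with in
Definition~\ref{d.trunc}. The \emph{$A_2$ condition} is
\begin{equation}\label{e.A2}
\mathcal A_2^2\equiv\sup_{z\in\mathbb C_+}P\sigma(z)\,P\omega(z)<\infty,
\qquad
P\nu(z)\equiv\int\frac{y}{|t-z|^2}\,\nu(dt).
\end{equation}
Here and below $z=\xi+iy$ lies in the upper half-plane $\mathbb C_+$. In
\cite{LSU} this condition is written with the kernel $|I|(|I|+\dist(t,I))^{-2}$.
That is comparable to the kernel above when $\xi$ is the center of $I$ and
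$y=|I|$, so the two versions are equivalent.

Nazarov, Treil and Volberg \cite{NTV,Vol} derived \eqref{e.norm} from
\eqref{e.test} and \eqref{e.A2} for weights that satisfy their Pivotal
Conditions. The main theorem of \cite{LSU} is Theorem~\ref{t.main} below under a
weaker pair of side conditions, the Energy Hypothesis and its dual. A simpler
proof under side conditions appeared in \cite{LSSU0}. The side conditions were
then removed by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey
\cite{Lac}, and Hyt\"onen \cite{Hyt} found the version that permits common point
masses; see also \cite{Primer,Saw}. These proofs rest on random grids, corona
decompositions, functional energy, and a recursive estimate of the stopping
form. Recently Li, Shen, Volberg and Wick \cite{LSVW} proved a two weight $T1$
theorem for the Riesz transforms, by a method which on the line avoids energy;
see also \cite{LSSW}. They use good cubes, a selection of generations in the
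dyadic tree, polynomial projections, and a matrix Carleson embedding theorem.

\begin{theorem}\label{t.main}
Let $\sigma$ and $\omega$ be weights with $\sigma(\{x\})\omega(\{x\})=0$ for
every $x\in\R$. Then \eqref{e.norm} holds if and only if
\begin{itemize}
\item the $A_2$ condition \eqref{e.A2} holds, and
\item both testing conditions \eqref{e.test} hold.
\end{itemize}
Moreover $\mathcal N\simeq\mathcal A_2+\mathcal H+\mathcal H^*$, with absolute
implied constants.
\end{theorem}

This contains the theorem of \cite{LSU}, along with its norm estimate. The
statement is that of \cite{LSSU,Lac}; our contribution is the proof.

\subsection{A condition on Cauchy kernels}

The work is done in finite dimensions, with the functions
$k_z(t)\equiv(t-z)^{-1}$ in the place of indicators.

\begin{definition}\label{d.discrete}
A pair of weights is \emph{discrete} if their supports are finite and disjoint.
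For such a pair, define $T:L^2(\sigma)\to L^2(\omega)$ and its adjoint by
\[
Tf(x)\equiv\int\frac{f(s)}{x-s}\,\sigma(ds),\qquad
T^*g(s)=\int\frac{g(x)}{x-s}\,\omega(dx).
\]
Let $\mathcal T$ be the larger of the two testing constants in \eqref{e.test},
formed with these untruncated operators. Let $\mathcal K$ be the best constant
in the \emph{Kernel Condition}
\begin{equation}\label{e.K}
\|Tk_z\|_\omega\le\mathcal K\|k_z\|_\sigma,\qquad
\|T^*k_z\|_\sigma\le\mathcal K\|k_z\|_\omega,\qquad z\in\mathbb C_+ .
\end{equation}
\end{definition}

\begin{theorem}\label{t.kernel}
For every discrete pair, $\|T\|\le6\mathcal K$.
\end{theorem}

The new point of the paper is the identity \eqref{e.main}, from which
Theorem~\ref{t.kernel} follows in a few lines. That theorem is proved in
\S\ref{s.cov} and \S\ref{s.main}, which can be read on their own. The other
sections are routine. In \S\ref{s.nec} we prove necessity and the bound
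$\mathcal K\lesssim\mathcal T+\mathcal A_2$, in \S\ref{s.red} we pass to discrete
pairs, and in \S\ref{s.remain} we estimate two positive operators.

Several ingredients are borrowed. Harmonic extensions and Bellman functions were
used to give sufficient conditions for \eqref{e.norm}, in terms of Green
potentials, by Nazarov, Treil and Volberg \cite[\S8]{NTVb}, and for one weight by
Petermichl and Wittwer \cite{PW}. These are the closest precedents for the method
that we know. Lemma~\ref{l.carleson} uses the familiar Bellman function of the
weighted Carleson embedding theorem \cite{NTVb}. Encoding a Carleson measure by
its potential is the idea of Uchiyama's lemma; see \cite{PTW}. The use of a
Blaschke factor in \S\ref{s.A2} comes from \cite{NTV}, and Lemma~\ref{l.hardy} is
a case of Muckenhoupt's form of Hardy's inequality \cite{Muc}. All of these are
proved here in the form needed. The one result we quote is the \emph{minimum
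principle}: a smooth function $U$ on $\mathbb C_+$ with $\Delta U\le0$, and with
$\liminf U\ge0$ at each point of $\R\cup\{\infty\}$, is nonnegative.

For general weights we use the same truncations as \cite{LSU}.

\begin{definition}\label{d.trunc}
Fix a smooth nondecreasing $\zeta$ that vanishes on $(-\infty,\frac12]$ and
equals $1$ on $[1,\infty)$, and put
\[
H_\varepsilon\nu(x)\equiv\int\frac{\zeta(|x-s|/\varepsilon)}{x-s}\,\nu(ds).
\]
The inequalities \eqref{e.norm}, for compactly supported $f$, and \eqref{e.test}
are understood to hold for $H_\varepsilon$, uniformly in $\varepsilon>0$.
\end{definition}

The truncated kernels are bounded, so by dominated convergence it does not matter
which endpoints belong to the intervals in \eqref{e.test}. All kernels are real,
so operator norms are the same over real and complex scalars.

\section{Necessary Conditions}\label{s.nec}

Clearly $\mathcal H,\mathcal H^*\le\mathcal N$. Here we obtain the $A_2$ condition
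from the norm inequality, and the Kernel Condition from the $A_2$ and testing
conditions. Note that $y\|k_z\|_\sigma^2=P\sigma(z)$.

\subsection{The $A_2$ Condition}\label{s.A2}

\begin{proposition}\label{p.A2}
If $\sigma$ and $\omega$ have no common point mass, then
$\mathcal A_2\le\mathcal N$.
\end{proposition}

\begin{proof}
The function $\theta(t)\equiv(t-\bar z)/(t-z)$ has modulus one on $\R$, and
$\theta(s)-\theta(x)=2iy(x-s)k_z(x)k_z(s)$. For a bounded interval $I$ and
$f=\one_I\overline{k_z}$, it follows that
\[
H_\varepsilon(\theta f\sigma)(x)-\theta(x)H_\varepsilon(f\sigma)(x)
=2iy\,k_z(x)\int\zeta(|x-s|/\varepsilon)|f(s)|^2\,\sigma(ds).
\]
The left side has $L^2(\omega)$ norm at most $2\mathcal N\|f\|_\sigma$. Integrate
against $f\omega$ to get
\[
y\iint\zeta(|x-s|/\varepsilon)|f(s)|^2|f(x)|^2\,\sigma(ds)\,\omega(dx)
\le\mathcal N\|f\|_\sigma\|f\|_\omega .
\]
By hypothesis the diagonal is a null set for $\sigma\times\omega$. So letting
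$\varepsilon\to0$ gives $y\|f\|_\sigma\|f\|_\omega\le\mathcal N$. Now let $I$
increase to $\R$.
\end{proof}

\subsection{The Kernel Condition}

\begin{proposition}\label{p.K}
For a discrete pair, $\mathcal K\le5\mathcal T+32\mathcal A_2$.
\end{proposition}

\begin{proof}
By symmetry it is enough to consider $Tk_z$. Put $\rho(t)\equiv|t-z|$, and for
$j\in\mathbb Z$ let
\[
E_j\equiv\{t\in\R:2^j\le\rho(t)<2^{j+1}\},\qquad
I_j\equiv\{t\in\R:\rho(t)<2^{j+2}\}.
\]
The sets $E_j$ partition $\R$, and $I_j\supset E_j$ is an interval, possibly
empty. Let $x\in E_j$. For $s\in I_j$ we have $\rho(s)\le4\rho(x)$, and we use
\begin{equation}\label{e.pf}
\frac{k_z(s)}{x-s}=k_z(x)\Bigl(\frac1{x-s}+k_z(s)\Bigr).
\end{equation}
For $s\notin I_j$ we have $\rho(s)\ge2\rho(x)$, and so $|x-s|\ge\rho(s)/2$.
Therefore
\[
|Tk_z(x)|\le2^{-j}|T\one_{I_j}(x)|
+4\int\frac{|k_z(s)|}{\max\{\rho(x),\rho(s)\}}\,\sigma(ds),\qquad x\in E_j .
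\]
By Hardy's inequality, Lemma~\ref{l.hardy}, the last term has $L^2(\omega)$ norm
at most $32\mathcal A_2\|k_z\|_\sigma$. For the first term,
\[
\sum_j4^{-j}\int_{E_j}|T\one_{I_j}|^2\,d\omega
\le\mathcal T^2\int\sum_{j\,:\,2^j>\rho(s)/4}4^{-j}\,\sigma(ds)
\le\tfrac{64}3\mathcal T^2\|k_z\|_\sigma^2 .\qedhere
\]
\end{proof}

\section{Poisson Averages, Covariance, Carleson Embedding}\label{s.cov}

In this section $\mu$ is a weight with finite support, and $f,g$ are real
functions on that support. Define smooth functions on $\mathbb C_+$ by
\[
\E^\mu f\equiv\frac{P(f\mu)}{P\mu},\qquad
\Cov_\mu(f,g)\equiv P(fg\mu)-\frac{P(f\mu)P(g\mu)}{P\mu}.
\]
Thus $|\E^\mu f|\le\max|f|$, and at each point $\Cov_\mu$ is a positive
semidefinite form. Expanding the square shows that
\begin{equation}\label{e.var}
P(|f-\lambda|^2\mu)=\Cov_\mu(f,f)+|\E^\mu f-\lambda|^2P\mu,
\qquad\lambda\in\mathbb C .
\end{equation}

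\begin{lemma}\label{l.cov}
For every smooth function $\Phi$ on $\mathbb C_+$,
\begin{equation}\label{e.product}
\Delta(\Phi\,\E^\mu f)=(\E^\mu f)\,\Delta\Phi
+2P\mu\;\nabla\E^\mu f\cdot\nabla\frac{\Phi}{P\mu}.
\end{equation}
In particular,
\begin{equation}\label{e.lapcov}
-\tfrac12\Delta\Cov_\mu(f,g)=P\mu\;\nabla\E^\mu f\cdot\nabla\E^\mu g .
\end{equation}
Also, $\Cov_\mu(f,g)$ tends to zero at each point of $\R\cup\{\infty\}$.
\end{lemma}

\begin{proof}
Write $u=P\mu$ and $a=\E^\mu f$. Both $u$ and $au$ are harmonic, so
$\Delta a=-2\nabla a\cdot\nabla u/u$. Inserting this in
$\Delta(a\Phi)=a\Delta\Phi+2\nabla a\cdot\nabla\Phi+\Phi\Delta a$ gives
\eqref{e.product}. The choice $\Phi=P(g\mu)$ gives \eqref{e.lapcov}.

For the last claim we may take $f=g$, by Cauchy--Schwarz. Given $t\in\R$, let
$\lambda=f(t)$ if $t$ is in the support of $\mu$, and $\lambda=0$ otherwise. The
finite measure $|f-\lambda|^2\mu$ vanishes near $t$, so its Poisson integral tends
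to zero at $t$, and also at $\infty$. Now use \eqref{e.var}.
\end{proof}

The next lemma is the Carleson embedding theorem in pointwise form. The Carleson
condition is the bound $W\le P\mu$ on the potential $W$.

\begin{lemma}\label{l.carleson}
Let $W$ be smooth on $\mathbb C_+$, with $\Delta W\le0$ and $0\le W\le P\mu$. Then
\[
\Psi\equiv P(f^2\mu)-\frac{P(f\mu)^2}{P\mu+W}
\]
satisfies $0\le\Psi\le P(f^2\mu)$ and
$-\Delta\Psi\ge\frac14(\E^\mu f)^2(-\Delta W)$.
\end{lemma}

\begin{proof}
We have $P(f^2\mu)\ge\Psi\ge\Cov_\mu(f,f)\ge0$. Put $w=P\mu+W$ and
$\alpha=P(f\mu)/w$, so that $|\alpha|\ge\frac12|\E^\mu f|$. Since $\alpha w$ is
harmonic,
\[
-\Delta\Psi=\Delta(\alpha^2w)
=2\alpha\Delta(\alpha w)+2w|\nabla\alpha|^2-\alpha^2\Delta w
\ge\alpha^2(-\Delta W).\qedhere
\]
\end{proof}

\section{The Reduction to Discrete Weights}\label{s.red}

We deduce Theorem~\ref{t.main} from Theorem~\ref{t.kernel}. Necessity was shown in
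\S\ref{s.nec}, so what remains is
\begin{equation}\label{e.goal}
\|H_\varepsilon(f\sigma)\|_\omega
\lesssim(\mathcal A_2+\mathcal H+\mathcal H^*)\|f\|_\sigma
\end{equation}
for compactly supported $f$. Pushing both weights forward under
$t\mapsto t/\varepsilon$ turns $H_\varepsilon$ into $H_1$ and multiplies both
sides by $\varepsilon$. So we take $\varepsilon=1$. Restricting both weights to a
large interval does not increase $\mathcal A_2$, $\mathcal H$ or $\mathcal H^*$.
By monotone convergence, we may therefore assume that they have compact support.

Let $\sigma'$ be the image of $\sigma$ under $s\mapsto s'\equiv\lfloor s\rfloor$,
and $\omega'$ the image of $\omega$ under
$x\mapsto x'\equiv\lfloor x\rfloor+\frac12$. This is a discrete pair. Denote its
operator by $T$ and its constants by $\mathcal A_2'$ and $\mathcal T'$. If $f'(n)$
is the $\sigma$-average of $f$ over $[n,n+1)$, then
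$\|f'\|_{\sigma'}\le\|f\|_\sigma$, and
\[
\widetilde Hf(x)\equiv\int\frac{f(s)}{x'-s'}\,\sigma(ds)=Tf'(x').
\]
Hence $\|\widetilde Hf\|_\omega\le\|T\|\,\|f\|_\sigma$. The kernels of $H_1$ and
$\widetilde H$ are bounded by $2$, and $|(x'-s')-(x-s)|\le\frac32$. So these
kernels differ by at most a constant times $(1+|x-s|^2)^{-1}$, and
Lemma~\ref{l.poisson} gives
\begin{equation}\label{e.error}
\|H_1(f\sigma)-\widetilde Hf\|_\omega\lesssim\mathcal A_2\|f\|_\sigma .
\end{equation}
Theorem~\ref{t.kernel} and Proposition~\ref{p.K} give
$\|T\|\lesssim\mathcal T'+\mathcal A_2'$. Thus \eqref{e.goal} follows from the next
lemma.

\begin{lemma}
We have $\mathcal A_2'\lesssim\mathcal A_2$ and
$\mathcal T'\lesssim\mathcal A_2+\mathcal H+\mathcal H^*$.
\end{lemma}

\begin{proof}
No mass has moved by more than $1$, so $P\sigma'\le4P\sigma$ and
$P\omega'\le4P\omega$ where $y\ge1$. For $y<1$ and any weight $\mu$ we have
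$P\mu(\xi+iy)\le y^{-1}P\mu(\xi+i)$. If $\xi$ is at distance at least $\frac14$
from the support of $\mu$, then also $P\mu(\xi+iy)\le17y\,P\mu(\xi+i)$. The second
bound applies to at least one of $\sigma'$ and $\omega'$, and we use the first for
the other. This proves $\mathcal A_2'\lesssim\mathcal A_2$.

Given a bounded interval $I$, let $J$ be the interval $\{s:s'\in I\}$, so that
$\sigma(J)=\sigma'(I)$. The integral $\int_I|T\one_I|^2\,d\omega'$ is a sum over
points $n+\frac12\in I$. By \eqref{e.error}, those with $n\in I$ contribute at most
\[
\int_J|\widetilde H\one_J|^2\,d\omega
\lesssim(\mathcal H+\mathcal A_2)^2\sigma'(I).
\]
There is at most one other point $p$. By Cauchy--Schwarz it contributes at most
\begin{align*}
\sigma'(I)\,\omega'(\{p\})\int\frac{\sigma'(ds)}{(p-s)^2}
&=\sigma'(I)\lim_{y\to0}P\omega'(p+iy)P\sigma'(p+iy)\\
&\le(\mathcal A_2')^2\sigma'(I).
\end{align*}
The dual testing condition is proved in the same way, with $J=\{x:x'\in I\}$ and
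the adjoint of \eqref{e.error}.
\end{proof}

\section{The Main Decomposition}\label{s.main}

We prove Theorem~\ref{t.kernel}. Fix a discrete pair, and real functions
$f\in L^2(\sigma)$ and $g\in L^2(\omega)$. Abbreviate
\begin{align*}
u&\equiv P\sigma, & a&\equiv\E^\sigma f, & c^*&\equiv\E^\sigma(T^*1),\\
v&\equiv P\omega, & b&\equiv\E^\omega g, & c&\equiv\E^\omega(T1).
\end{align*}
For a real measure $\nu$ of finite support, split the Cauchy integral into real and
imaginary parts:
\[
C\nu(z)\equiv\int\frac{\nu(dt)}{z-t}=Q\nu(z)-iP\nu(z).
\]
The Cauchy--Riemann equations say that $\nabla Q\nu=\nabla^\perp P\nu$, where
$\nabla^\perp\equiv(-\partial_y,\partial_\xi)$.

\subsection{The Identity}

The function that carries the form $\langle Tf,g\rangle_\omega$ is
\begin{equation}\label{e.B}
B\equiv\Cov_\omega(Tf,g)+b\,\Cov_\sigma(f,T^*1).
\end{equation}

\begin{proposition}\label{p.main}
On $\mathbb C_+$ we have
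\begin{equation}\label{e.main}
\begin{split}
-\tfrac12\Delta B={}&av\,\nabla c\cdot\nabla b+bu\,\nabla c^*\cdot\nabla a\\
&+v\,\nabla b\cdot\bigl[(c-Q\sigma)\nabla a+u\nabla^\perp a\bigr].
\end{split}
\end{equation}
\end{proposition}

We call the first two terms the \emph{paraproducts}, and the third the
\emph{diagonal term}.

\begin{proof}
Put $\Phi\equiv P((Tf)\omega)-\Cov_\sigma(f,T^*1)$, so that
$B=P(g(Tf)\omega)-b\Phi$. By \eqref{e.product} and then \eqref{e.lapcov},
\begin{equation}\label{e.step}
\begin{split}
-\tfrac12\Delta B&=\tfrac12b\,\Delta\Phi+v\,\nabla b\cdot\nabla(\Phi/v)\\
&=bu\,\nabla c^*\cdot\nabla a+v\,\nabla b\cdot\nabla(\Phi/v).
\end{split}
\end{equation}
To compute $\Phi/v$, integrate the identity
\[
\frac1{(z-s)(z-x)}=\frac1{x-s}\Bigl(\frac1{z-x}-\frac1{z-s}\Bigr)
\]
against $\phi(s)\,\sigma(ds)\,\omega(dx)$, for a real function $\phi$. The result is
\[
C(\phi\sigma)\,C\omega=C((T\phi)\omega)-C(\phi(T^*1)\sigma).
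\]
Fix $z$, and take $\phi=f-a(z)$. Then $P(\phi\sigma)(z)=0$, so $C(\phi\sigma)(z)$
is real. Taking imaginary parts at $z$, we find
\[
\bigl(Q(f\sigma)-aQ\sigma\bigr)v=P((Tf)\omega)-acv-\Cov_\sigma(f,T^*1).
\]
As $z$ was arbitrary, $\Phi/v=Q(f\sigma)+a(c-Q\sigma)$ throughout $\mathbb C_+$.
Finally, $\nabla Q(f\sigma)=\nabla^\perp(au)$ and $\nabla Q\sigma=\nabla^\perp u$,
so that
\[
\nabla(\Phi/v)=u\nabla^\perp a+(c-Q\sigma)\nabla a+a\nabla c .
\]
Substitute this in \eqref{e.step}.
\end{proof}

\subsection{The Diagonal Term}

By \eqref{e.pf} we have $Tk_z=(T1-C\sigma(z))k_z$. So \eqref{e.var}, with
$\lambda=C\sigma(z)$, shows that the first inequality in \eqref{e.K}, squared and
multiplied by $y$, is
\begin{equation}\label{e.Kpoint}
\Cov_\omega(T1,T1)+v\,|c-C\sigma|^2\le\mathcal K^2u .
\end{equation}
Here $|c-C\sigma|^2=(c-Q\sigma)^2+u^2$, and in particular $\mathcal K>0$.
Multiplying both weights by a constant multiplies $\|T\|$ and $\mathcal K$ by that
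constant. \emph{From now on we assume that $\mathcal K=1$.}

The vectors $\nabla a$ and $\nabla^\perp a$ are orthogonal and of equal length, so
the bracket in \eqref{e.main} has length $|c-C\sigma|\,|\nabla a|$. By
\eqref{e.Kpoint}, the diagonal term is at most
\begin{equation}\label{e.diag}
\sqrt{uv}\,|\nabla a|\,|\nabla b|\le\tfrac12u|\nabla a|^2+\tfrac12v|\nabla b|^2 .
\end{equation}

\subsection{The Paraproducts}

Let $W\equiv\Cov_\omega(T1,T1)$. Then $0\le W\le u$ by \eqref{e.Kpoint}, and
$-\frac12\Delta W=v|\nabla c|^2$ by \eqref{e.lapcov}. Let $\Psi$ be the function of
Lemma~\ref{l.carleson} for $\sigma$, $f$ and $W$. Then
\begin{equation}\label{e.para1}
av\,\nabla c\cdot\nabla b\le v|\nabla b|^2+\tfrac14a^2v|\nabla c|^2
\le v|\nabla b|^2-\tfrac12\Delta\Psi .
\end{equation}
Exchanging the weights replaces $T$ by $-T^*$. So the second inequality in
\eqref{e.K} gives $0\le W^*\le v$ for $W^*\equiv\Cov_\sigma(T^*1,T^*1)$. With
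$\Psi^*$ the function of Lemma~\ref{l.carleson} for $\omega$, $g$ and $W^*$, we get
\begin{equation}\label{e.para2}
bu\,\nabla c^*\cdot\nabla a\le u|\nabla a|^2-\tfrac12\Delta\Psi^* .
\end{equation}

\subsection{The Minimum Principle}

Set
\[
S\equiv\tfrac32\Cov_\sigma(f,f)+\tfrac32\Cov_\omega(g,g)+\Psi+\Psi^* .
\]
Add \eqref{e.diag}, \eqref{e.para1} and \eqref{e.para2}. In view of \eqref{e.main}
and \eqref{e.lapcov}, the result is $-\Delta B\le-\Delta S$. Moreover $S\ge0$,
while $B$ tends to zero at each point of $\R\cup\{\infty\}$, by Lemma~\ref{l.cov}
and the boundedness of $b$. The minimum principle, applied to $S-B$, gives
\begin{equation}\label{e.majorant}
B\le S\le\tfrac52\bigl(P(f^2\sigma)+P(g^2\omega)\bigr)
\qquad\text{on }\mathbb C_+ .
\end{equation}

Evaluate this at $z=iy$, multiply by $y$, and let $y\to\infty$. For every $\nu$ of
finite support, $yP\nu(iy)\to\nu(\R)$. If $\int g\,d\omega=0$, then $b(iy)\to0$,
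and \eqref{e.B} shows that $yB(iy)\to\langle Tf,g\rangle_\omega$. Thus
\[
\langle Tf,g\rangle_\omega\le\tfrac52\bigl(\|f\|_\sigma^2+\|g\|_\omega^2\bigr).
\]
It follows that $\|T^*g\|_\sigma\le5\|g\|_\omega$ for all $g$ orthogonal to the
constants. Since $-iy\,k_{iy}\to1$ pointwise, \eqref{e.K} also gives
$\|T^*1\|_\sigma\le\|1\|_\omega$. Hence $\|T\|=\|T^*\|\le6$, and
Theorem~\ref{t.kernel} is proved. \qed

\begin{remark}
In \cite{LSU} the symbol of each paraproduct is localized to a stopping interval,
and the Energy Hypothesis controls the errors that this creates. In \eqref{e.main}
the symbols are $T1$ and $T^*1$ themselves, and there are no such errors. The two
summands on the left of \eqref{e.Kpoint} are exactly the potential of the first
paraproduct and the quantity that governs the diagonal term.
\end{remark}

\section{The Remaining Estimates}\label{s.remain}

Two standard bounds for positive operators were postponed. Both use only the $A_2$
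condition.

\subsection{Hardy's Inequality}

The argument is that of \cite{Muc}; the same kernel occurs in
\cite[Lemma 2.2]{LSVW}.

\begin{lemma}\label{l.hardy}
For a discrete pair, $z\in\mathbb C_+$ and $\rho(t)=|t-z|$, the kernel
$1/\max\{\rho(x),\rho(s)\}$ defines an operator from $L^2(\sigma)$ to $L^2(\omega)$
of norm at most $8\mathcal A_2$.
\end{lemma}

\begin{proof}
By duality and symmetry, it suffices to bound the part of the kernel where
$\rho(s)\le\rho(x)$ by $4\mathcal A_2$ in norm. Put $\nu\equiv\rho^{-2}\omega$, and
for $r>0$ let
\[
M(r)\equiv\sigma(\{\rho\le r\})^{1/2},\qquad N(r)\equiv\nu(\{\rho\ge r\})^{1/2}.
\]
At $w=\xi+ir$ we have $|t-w|^2\le\rho(t)^2+r^2$. Hence $P\sigma(w)\ge M(r)^2/(2r)$
and $P\omega(w)\ge rN(r)^2/2$, so that $M(r)N(r)\le2\mathcal A_2$. Summing the
inequality $(\beta^2-\alpha^2)/\beta\le2(\beta-\alpha)$, for $0\le\alpha<\beta$,
over the jumps of $M$ and of $N$ gives
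\[
\int_{\rho\le r}\frac{d\sigma}{M(\rho)}\le2M(r),\qquad
\int_{\rho\ge r}\frac{d\nu}{N(\rho)}\le2N(r).
\]
For $\phi\ge0$, Cauchy--Schwarz and these three bounds yield
\begin{align*}
\int\Bigl(\int_{\rho\le\rho(x)}\phi\,d\sigma\Bigr)^2\nu(dx)
&\le2\int M(\rho(x))\int_{\rho\le\rho(x)}\phi^2M(\rho)\,d\sigma\;\nu(dx)\\
&\le4\mathcal A_2\int\phi(s)^2M(\rho(s))
  \int_{\rho\ge\rho(s)}\frac{d\nu}{N(\rho)}\;\sigma(ds)\\
&\le16\mathcal A_2^2\|\phi\|_\sigma^2 .\qedhere
\end{align*}
\end{proof}

\subsection{The Poisson Operator at One Scale}

\begin{lemma}\label{l.poisson}
For any pair of weights, the kernel $(1+|x-s|^2)^{-1}$ defines an operator from
$L^2(\sigma)$ to $L^2(\omega)$ of norm $\lesssim\mathcal A_2$.
\end{lemma}

\begin{proof}
The measure $\tau(dx)\equiv P\sigma(x+i)\,\omega(dx)$ gives each interval $[n,n+1)$
mass at most $4P\sigma(n+i)\cdot2P\omega(n+i)\le8\mathcal A_2^2$. By
Cauchy--Schwarz,
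\begin{align*}
\int\Bigl(\int\frac{|f(s)|\,\sigma(ds)}{1+|x-s|^2}\Bigr)^2\omega(dx)
&\le\int|f(s)|^2\int\frac{\tau(dx)}{1+|x-s|^2}\,\sigma(ds)\\
&\lesssim\mathcal A_2^2\|f\|_\sigma^2 .\qedhere
\end{align*}
\end{proof}

\end{document}
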